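\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\F}{\mathcal F}

\title{A universal bound on the supertransitivity of infinite depth subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a number $n_0$, independent of the index, such that every
$n_0$-supertransitive subfactor planar algebra of index greater than $4$ is
either Temperley--Lieb or of finite depth.
\end{abstract}

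\section{Introduction}

Every subfactor planar algebra comes from a subfactor \cite{popa,gjs,jsw}. This
leaves the question of which planar algebras exist, and in particular of how
closely one of them can imitate the Temperley--Lieb algebra $TL$. A planar
algebra $\mathfrak P=(P_m)$ is \emph{$r$-supertransitive} if $P_r=TL_r$. Jones
asked in \cite{quad} whether, above index $4$, there are $r$-supertransitive
planar algebras other than $TL$ for every $r$; see also \cite[Question 2]{amp}.
The record is $r=7$, held by the extended Haagerup subfactor \cite{bmps}.
Bounds have been obtained at small index \cite{jms,amp} and for principal graphs
of prescribed shape, by quadratic tangles \cite{quad} and by number theory
\cite{cms,cg}. We assume nothing about the size of the index or the shape of the
graph.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ such that every $n_0$-supertransitive
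subfactor planar algebra of index greater than $4$ is either Temperley--Lieb or
of finite depth.
\end{theorem}

So for infinite depth the answer to Jones' question is no. A finite depth index
is a cyclotomic integer \cite{eno}, so the theorem settles the question, with one
bound, at all but countably many indices. A short supplementary argument deals
with the integers.

\begin{corollary}\label{cor}
Suppose the index is greater than $4$ and is either a rational integer or not a
cyclotomic integer. Then $TL$ is the only $n_0$-supertransitive subfactor planar
algebra of that index.
\end{corollary}

We do not settle the remaining case, finite depth with irrational index. Our
$n_0$ is effective but large.

The proof shows that an infinite principal graph would have norm both well below
$\delta$ and close to $\delta$. The first half is a spectral argument in the
style of \.Zuk \cite{zuk}. The second half, which is the main point, uses the
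Poisson boundary of \cite{izumi,ny}. We move an operator to many different places
by a lowest weight vector, obtain almost orthogonal copies which the boundary
cannot tell apart, and apply Bessel's inequality. Ivanov's diameter bound for
distance-regular graphs \cite{ivanov} was a guide. As in \cite{jsw}, the
calculations rest on an orthogonal decomposition into vectors killed by caps,
with cups added.

\section{Setup.}

Let $\mathfrak P\neq TL$ be a subfactor planar algebra with
$\delta=q+q^{-1}>2$, $q>1$, and let $n$ be least with $P_n\neq TL_n$. We suppose
$n\geq2$. By Haagerup's classification (see \cite{jms}) we have
$\delta^2\geq(5+\sqrt{13})/2$, so $q>1.3$. We write $a\lesssim b$ if $a\leq Cb$
for an \emph{absolute} constant $C$, and $a\asymp b$ if also $b\lesssim a$. These
constants never depend on $q$, on $n$, or on the parameters chosen later.

We work in the unitary $2$-category of $\mathfrak P$, whose objects we take to be
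projections. Shadings are implicit and both are allowed throughout. The object
consisting of $m$ parallel strings is written $m$, and identity strings are
omitted when their position is clear. The trace $\Tr$ closes all strings, so
$\|z\|_2=\Tr(z^*z)^{1/2}$ is invariant under rotation. The maps $\Tr_s$ and
$\Tr^L_s$ close the last and the first $s$ strings. A simple object $Y$ has
dimension $d(Y)\geq1$.

Let $f_m$ be the Jones--Wenzl projection and $d_m=\Tr f_m=[m+1]\asymp q^m$. Let
$\cup_i$ insert $i$ nested cups at the junction of $f_a\otimes f_b$, let
$\cap_i=\cup_i^*$, and put $V_i=(f_a\otimes f_b)\cup_if_{a+b-2i}$. Then
(see \cite{kl})
\begin{equation}\label{fusion}
f_a\otimes f_b=\sum_i\theta_i^{-1}V_iV_i^*,\qquad V_i^*V_i=\theta_if_{a+b-2i},
\end{equation}
\[
\theta_i=\frac{[a+b-i+1]!\,[i]!\,[a-i]!\,[b-i]!}{[a]!\,[b]!\,[a+b-2i+1]!}\asymp q^i .
\]
For the estimate, substitute
$[m]!=q^{m(m-1)/2}(1-q^{-2})^{-m}\prod_{l\leq m}(1-q^{-2l})$.

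The next lemma is due to Vaes and Vergnioux \cite{vv}. We include a proof because
we need the constant to be uniform.

\begin{lemma}\label{vv}
If two intervals of strings $I,J$ overlap in $m$ strings, their Jones--Wenzl
projections satisfy $\|f_If_J-f_{I\cup J}\|\lesssim q^{-m}$.
\end{lemma}
\begin{proof}
Suppose $|I|=N$ and $J$ extends one string beyond $I$. Then $f_I-f_{I\cup J}$ is
a minimal projection of $TL_{N+1}$ of trace $d_{N-1}$, so the square of the norm
is
\[
\frac{d_Nd_{m+1}/d_m-d_{N+1}}{d_{N-1}}=\frac{d_{N-m-1}}{d_md_{N-1}}\leq q^{-2m}.
\]
In general add the strings of $J\setminus I$ one at a time and sum a geometric
series.
\end{proof}

\begin{definition}
Let $A$ be an object and $z\in\End(A\otimes f_m)$. Read around the right side of
the box, the last $m$ top legs and the last $m$ bottom legs form a copy of
$f_m\otimes f_m$. Applying \eqref{fusion} to these legs gives an orthogonal
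decomposition $z=\sum_{i=0}^mz_i$. We say $z_i$ has \emph{defect} $i$, and write
$z_{<s}$ and $z_{\geq s}$ for the obvious partial sums.
\end{definition}

For $j\geq1$, an element $y\in\End(A\otimes f_j)$ has defect $0$ exactly when
$\Tr_1y=0$. For $y$ of defect $0$ and $m\geq j$ put $y^{(m)}=f_m(y\otimes1)f_m$.
These are the elements of defect $i=m-j$, and
$\|y^{(m)}\|_2^2=\theta_i\|y\|_2^2$. Since $f_{2j}$ occurs at most once in
$f_{m-1}\otimes f_{m-1}$ within $TL$, closing a string gives
\begin{equation}\label{close}
\Tr_1y^{(m)}=\frac{[m+j+1][m-j]}{[m]^2}\,y^{(m-1)},
\end{equation}
the coefficient being a ratio of two $\theta$'s. In the same way $\Tr_s$ kills
the defects less than $s$, and multiplies the squared norm in defect $i\geq s$ by
a ratio $\theta_i/\theta_{i-s}$. Thus
\begin{equation}\label{tail}
\|z_{\geq s}\|_2^2\asymp q^{-s}\|\Tr_sz\|_2^2 .
\end{equation}

Now we bring in supertransitivity. The object $f_j$ is simple for $j<n$. Fix
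$T\in P_n$ orthogonal to $TL_n$ with $\|T\|_2=1$. Every cap kills $T$, so $T$
absorbs a Jones--Wenzl projection on any interval of its legs. If $S$ is a
rotation of $T$ with $j<n$ inputs, then
\begin{equation}\label{perfect}
S^*S=f_j/d_j,\qquad \|SS^*\|_2^2=1/d_j .
\end{equation}
Taking $j=n-1$ we get isometries
\[
v=\sqrt{d_{n-1}}\,S:f_{n-1}\to f_{n+1},
\]
one for each shading.

\begin{lemma}\label{transport}
Let $2\ell<n$ and let $y\in\End(A\otimes f_\ell)$ satisfy $\Tr_ty=0$. Let $S$ be
a rotation of $T$ or $T^*$ with $\ell+e$ inputs and at least $s$ outputs. If
$e+s+t\leq n$ then
\[
\|\Tr_s\big(S(y\otimes1_e)S^*\big)\|_2^2\lesssim q^{-e-s-2\ell}\|y\|_2^2 .
\]
The same holds with left and right exchanged.
\end{lemma}
\begin{proof}
Regard $y$ as a morphism into its last $2\ell$ legs. The operator in question is
$\Lambda y$, where $\Lambda$ consists of $S$ and $S^*$ joined along $e+s$
consecutive legs. The $f_{2\ell-2i}$ are simple and distinct, so
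\[
\|\Lambda y\|_2^2=\sum_{i<t}
\frac{\|y_i\|_2^2\,\|\Lambda V_i\|_2^2}{\theta_i\,d_{2\ell-2i}} .
\]
Now $\Lambda\cup_i$ consists of $S$ and $S^*$ joined along $e+s+i<n$ legs. Hence
$\|\Lambda V_i\|_2^2\leq1/d_{e+s+i}$ by \eqref{perfect}, and the powers of $q^i$
cancel.
\end{proof}

\section{The spectrum of the principal graph.}

\begin{proposition}\label{gap}
If $n$ exceeds an absolute constant, neither principal graph has spectrum in the
interval $(q^{8/9}+q^{-8/9},\delta)$.
\end{proposition}
\begin{proof}
Consider real functions $h$ on the vertices, with
$\ip h{h'}=\sum_Yd(Y)^2h(Y)h'(Y)$. Let $H_{Y,j}\in\End(Y\otimes f_j)$ act by
$h(Z)$ on the $Z$-isotypic part, and put
\[
(K_jh)(Y)=\frac{\Tr H_{Y,j}}{d(Y)d_j}.
\]
Then $\delta K_1$ is unitarily equivalent to the adjacency operator, and
$d_jK_j$ is its $j$th Chebyshev polynomial.

Put $w=\lfloor n/7\rfloor$, $a=3w$, $b=n-w$ and $c=n-2w$, so $a+b+c=2n$. Let $S$
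be a rotation of $T$ with $b$ inputs, and let
\[
\omega=SS^*-f_{a+c}/d_{a+c}\in\End(f_a\otimes f_c).
\]
By \eqref{perfect} we have $\|\omega\|_2^2\leq1/d_b$, and for finitely supported
$h$
\[
\ip h{(K_b-K_{a+c})h}=\sum_Zd(Z)h(Z)\Tr\big(H_{Z,a+c}(1_Z\otimes\omega)\big).
\]
Decompose $Z\otimes f_a$ into simple objects $Y$. An isometry $Y\to Z\otimes f_a$
rotates to $(d(Y)/d(Z))^{1/2}$ times an isometry $Z\to Y\otimes f_a$. So the sum
equals
\[
\sum_Yd(Y)\ip{H_{Y,a}}{(1_Y\otimes\Lambda)H_{Y,c}} .
\]
Here $H_{Y,j}$ is regarded as a morphism $Y\to Y\otimes f_j\otimes f_j$, and
$\Lambda:f_c\otimes f_c\to f_a\otimes f_a$ is $\omega$ turned on its side.

By \eqref{perfect} again, $\Tr^L_{a-j}\omega=0$ when $j+c<n$, and
$\Tr_c\omega=0$. The first fact says that the range of $\Lambda$ involves only
the simple objects $f_{2j}$ with $2w\leq j\leq3w$. Therefore
$\|\Lambda\|^2\leq1/(d_bd_{4w})$. Together the two facts allow us to subtract the
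scalar $h(Y)$ from both $H_{Y,a}$ and $H_{Y,c}$. Since
\[
\sum_Yd(Y)\|H_{Y,j}-h(Y)\|_2^2=2d_j\ip h{(1-K_j)h}
\]
and $d_ad_c/(d_bd_{4w})\asymp q^{-2w}$, we obtain
\begin{equation}\label{mixing}
|\ip h{(K_b-K_{a+c})h}|\lesssim
q^{-w}\ip h{(1-K_a)h}^{1/2}\ip h{(1-K_c)h}^{1/2}.
\end{equation}

Suppose $t+t^{-1}$ is in the spectrum, with $q^{1/2}\leq t<q$. Put $u=\log(q/t)$
and $\varphi_j=[j+1]_t/[j+1]_q$. Then
\[
\log\frac{\varphi_j}{\varphi_{j+1}}=\int_{\log t}^{\log q}\int_{j+1}^{j+2}
g(Jx)\,dJ\,dx,\qquad g(z)=\coth z-\frac z{\sinh^2z}.
\]
We have $0<g\leq1$ and $g(z)\to1$ as $z\to\infty$. So $\varphi_j\geq e^{-ju}$ for
all $j$, and $\varphi_{n+w}\leq e^{-wu}\varphi_{n-w}$ for large $n$. Applying
\eqref{mixing} to approximate eigenvectors, and using $n\leq8w$, we find
\[
e^{-nu}(1-e^{-wu})\lesssim q^{-w}(1-e^{-nu})\leq8q^{-n/8}(1-e^{-wu}).
\]
For large $n$ this forces $u\geq\frac19\log q$.
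\end{proof}

\begin{corollary}\label{norm}
If moreover $\mathfrak P$ has infinite depth, both principal graphs have norm at
most $q^{8/9}+q^{-8/9}$.
\end{corollary}
\begin{proof}
Otherwise $\delta$ is an isolated point of the spectrum, so $K_1h=h$ for some
nonzero $h$ of finite norm. Then $\ip h{(1-K_1)h}=0$, so $h$ is constant and
$\sum d(Y)^2<\infty$. As $d(Y)\geq1$, the graph is finite.
\end{proof}

\section{Harmonic elements.}

\begin{definition}
For an object $A$, let $\F(A)$ be the Hilbert space of sequences
$F_m\in\End(A\otimes m)$ such that
\begin{enumerate}
\item $(1_A\otimes w)F_m=F_{m'}(1_A\otimes w)$ for all $w\in\Hom(m,m')$;
\item $\Tr_1F_{m+1}=\delta F_m$;
\item the increasing limit $\|F\|^2=\lim_m\delta^{-m}\|F_m\|_2^2$ is finite.
\end{enumerate}
For $z\in\End(A\otimes m)$ put $\ip Fz=\Tr(F_m^*z)$.
\end{definition}

Condition 1 says that $\ip F{wz}=\ip F{zw}$ whenever $w$ does not touch $A$.

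\begin{lemma}\label{restrict}
Let $F\in\F(A)$ and let $Q\in TL_m$ be a projection. Then
$FQ=(F_{m+l}Q)_{l\geq0}$ lies in $\F(A\otimes m)$ and
$\|FQ\|^2=\Tr(Q)\|F\|^2$. In particular
$|\ip Fz|\leq\Tr(Q)^{1/2}\|F\|\,\|z\|_2$ for $z\in\End(A\otimes Q)$.
\end{lemma}
\begin{proof}
By the Schwarz inequality the operators $\delta^{-l}\Tr_l(F_{m+l}^*F_{m+l})$
increase with $l$. Their limits $G_m$ satisfy conditions 1 and 2. So the numbers
$\Tr(G_mf_m)$ satisfy the Chebyshev recursion, and equal $d_m\|F\|^2$. Finally
$Q$ is a sum of projections equivalent to Jones--Wenzl projections.
\end{proof}

\begin{lemma}\label{lengthen}
Let $z\in\End(A\otimes f_m)$ have defect $i$. Then for all $F\in\F(A)$
\[
\ip F{(z\otimes1_e)f_{m+e}}=\psi\ip Fz ,
\]
where $\psi$ depends only on $q,m,i,e$, and
$0\leq q^{-e}\psi-1\lesssim q^{-2}$.
\end{lemma}
\begin{proof}
Let $y\in\End(A\otimes f_j)$ have defect $0$ and put $\Psi(m)=\ip F{y^{(m)}}$.
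Condition 2, the decomposition $f_m\otimes1\cong f_{m+1}\oplus f_{m-1}$ and
\eqref{close} give $\Psi(j+1)=\delta\Psi(j)$ and, for $m>j$,
\[
\delta\Psi(m)=\Psi(m+1)+\gamma_m\Psi(m-1),\qquad
\gamma_m=1-\frac{[j][j+1]}{[m][m+1]} .
\]
So $\Psi(m+1)=r_m\Psi(m)$, where $r_j=\delta$ and
$r_m=\delta-\gamma_m/r_{m-1}$. Since $0\leq1-\gamma_m\leq q^{-2(m-j)}$, induction
gives $0\leq r_{j+l}-q\leq(l+1)q^{-1-2l}$. The number $\psi$ is a product of $e$
consecutive $r$'s.
\end{proof}

\begin{definition}
For $k\geq1$ let $\varepsilon_k$ be the least constant such that
\[
|\ip Fx|\leq\varepsilon_k\,d_k^{1/2}\|F\|\,\|x\|_2
\]
for all objects $A$, all $F\in\F(A)$ and all $x\in\End(A\otimes f_k)$ of
defect $0$.
\end{definition}

By Lemma \ref{restrict}, $\varepsilon_k\leq1$. It is essential that $A$ is
arbitrary here.

\begin{lemma}\label{use}
Let $Q$ be a Temperley--Lieb projection, $m\geq k+s$ and
$z\in\End(A\otimes Q\otimes f_m)$. For $F\in\F(A)$,
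\[
|\ip Fz|\lesssim(\Tr(Q)d_m)^{1/2}\|F\|
\big(\varepsilon_k\sqrt s\,\|z\|_2+\|z_{\geq s}\|_2\big).
\]
\end{lemma}
\begin{proof}
Lemma \ref{restrict} takes care of $z_{\geq s}$. For $i<s$ write $z_i=y^{(m)}$.
Then $\|y\|_2\asymp q^{-i/2}\|z_i\|_2$, and $|\ip F{z_i}|\lesssim q^i|\ip Fy|$ by
Lemma \ref{lengthen}. Apply the definition of $\varepsilon_k$ to $y$ and
$F(Q\otimes f_{m-i-k})$. This gives
\[
|\ip F{z_i}|\lesssim\varepsilon_k(\Tr(Q)d_m)^{1/2}\|F\|\,\|z_i\|_2 .
\]
Now sum over $i<s$ by Cauchy--Schwarz.
\end{proof}

\section{The main estimate.}

\begin{theorem}\label{estimate}
Let $s$ exceed an absolute constant, let $k=(s^2+2)s$, and suppose $n>4k$. Then
$\varepsilon_k\lesssim q^{2-s}$.
\end{theorem}

We will bound $\varepsilon_k$ by half of itself plus a small error. Throughout
this section fix $F\in\F(A)$ and $x\in\End(A\otimes f_k)$ of defect $0$, with
$\|F\|=\|x\|_2=1$. The integer $\ell$ runs over the $s^2$ values
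$2s,3s,\dots,(s^2+1)s$, and
\[
e=n-1-\ell,\qquad e'=n+1-2k,\qquad \eta=\varepsilon_k\sqrt s+q^{2-s}.
\]

\subsection*{Moving $x$.}

Let $v_\ell$ be $v$ acting on the last $\ell$ strings of $x$ and on $e$ new
strings. Put
\[
X=v_\ell(x\otimes1_e)v_\ell^*\in\End(A\otimes f_{k-\ell}\otimes f_{n+1}).
\]
Since $v^*v=f_{n-1}$, Lemma \ref{lengthen} applies to
$F1_{k-\ell}\in\F(A\otimes(k-\ell))$ and gives
\begin{equation}\label{move}
|\ip Fx|\leq q^{-e}|\ip FX| .
\end{equation}
Decompose $X=\sum X_i$ by defect with respect to its last $2k$ strings. By Lemma
\ref{transport} and \eqref{tail},
\begin{equation}\label{Xnorm}
\|X\|_2\lesssim q^{e/2},\qquad \|X_{\geq s}\|_2\lesssim q^{e/2-s}.
\end{equation}

The range of $v$ occupies only about $q^{-2}$ of $f_{n+1}$. Using $X$ directly
would therefore cost a factor $q$, and the final bound would depend on the index.
We recover this factor with a second copy of $v$, used backwards.

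Put $c=d_{n-1}/d_{n+1}\asymp q^{-2}$ and $p=vv^*-cf_{n+1}$. Then
$\|p\|_2^2\leq d_{n-1}$, and $\Tr_2p=\Tr^L_2p=0$ by \eqref{perfect}. Let
$cf_{n+1}=vv^*-p$ act on the last $2k$ strings of $X$ and on $e'$ new strings.
Lemma \ref{lengthen} gives
$\ip F{(X_i\otimes1_{e'})f_{n+1}}=\psi_i\ip F{X_i}$. With condition 1 we get
\begin{equation}\label{three}
\ip FX=\ip F{z^1}+\ip F{z^2}+\ip F{z^3},
\end{equation}
where, with $b=v_\ell^*\,p\,v_\ell$,
\begin{gather*}
z^1=\sum_i(1-q^{-e'}\psi_i)X_i,\qquad
z^2=c^{-1}q^{-e'}v^*(X\otimes1_{e'})v,\\
z^3=-c^{-1}q^{-e'}(x\otimes1)b .
\end{gather*}
To the right of the first $k$ strings these three operators are supported under
\[
R_1=f_{e+2-2k}\otimes f_{2k},\qquad R_2=f_{e+2-2k}\otimes f_{n-1},\qquad
R_3=f_e\otimes f_{e'}
\]
respectively. Note that $\Tr R_1\asymp q^{e+2}$ and
$\Tr R_2\asymp\Tr R_3\asymp q^{e+e'}$.

\begin{lemma}\label{size}
For $G\in\F(A\otimes k)$ and $a=1,2,3$ we have
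$|\ip G{z^a}|\lesssim q^e\eta\|G\|$.
\end{lemma}
\begin{proof}
We use Lemma \ref{use}, taking defects in the last factor of $R_a$.

By \eqref{Xnorm} and Lemma \ref{lengthen}, $\|z^1\|_2\lesssim q^{e/2-2}$ and
$\|z^1_{\geq s}\|_2\lesssim q^{e/2-2-s}$.

For $z^2$ split $X=X_{<s}+X_{\geq s}$. Lemma \ref{transport}, with $2k$ in place
of $\ell$ and $t=s$, gives
\[
\|\Tr_j\big(v^*(X_{<s}\otimes1)v\big)\|_2^2\lesssim q^{e+e'-4-j}
\qquad(j=0,s).
\]
Trivially
$\|v^*(X_{\geq s}\otimes1)v\|_2\leq d_{e'}^{1/2}\|X_{\geq s}\|_2$. So by
\eqref{tail} and \eqref{Xnorm},
\[
\|z^2\|_2\lesssim q^{(e-e')/2},\qquad
\|z^2_{\geq s}\|_2\lesssim q^{(e-e')/2+2-s}.
\]

For $z^3$ apply the mirror image of Lemma \ref{transport} to $p$, with $t=2$:
\begin{equation}\label{bnorm}
\|\Tr^L_jb\|_2^2\lesssim q^{\ell+e+e'-4-j}\qquad(j=0,s).
\end{equation}
The left partial trace of $x^*x$ onto its last $\ell$ strings is
$f_\ell/d_\ell$. Hence $\|(x\otimes1)b\|_2^2=\|b\|_2^2/d_\ell$, and
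$\|z^3\|_2\lesssim q^{(e-e')/2}$. Finally $\Tr_2p=0$ gives $z^3_{\geq2}=0$.
\end{proof}

\subsection*{Orthogonality.}

For $1\leq j\leq k$ call the legs of $A$ and of the first $k-j$ strings, top and
bottom, the \emph{outer} legs. Let $x_{[j]}$ be $x$ regarded as a morphism from
its last $2j$ legs to the outer legs. As $x$ has defect $0$ and $f_{2j}$ is
simple, $x_{[j]}^*x_{[j]}=f_{2j}/d_{2j}$. So
\[
\Pi_j=d_{2j}\,x_{[j]}x_{[j]}^*
\]
is a projection.

Let $\Pi_j$ act on the outer legs of elements of $\End(A\otimes m)$, for
$m\geq k-j$. Its range consists of the operators obtained by attaching a morphism
to the last $2j$ legs of $x$. Hence $\Pi_j\leq\Pi_{j+1}$ whenever both are
defined. Also $\Pi_j$ commutes with every operation on the strings after the
first $k-j$. It therefore defines an orthogonal projection of $\F(A\otimes m)$.

\begin{lemma}\label{proj}
Let $2s\leq j\leq k$, and let $z$ be obtained by attaching
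$\Lambda=\Lambda(f_j\otimes f_j)$ to the last $2j$ legs of $x$. Let $\tr_s$ join
the $s$ extreme inputs on each side of $\Lambda$ to the $s$ extreme outputs on
that side. Then
\[
\|\Pi_{j-s}z\|_2\lesssim
q^{-j-s}\big(\|\tr_s\Lambda\|_2+q^{2s-j}\|\Lambda\|_2\big).
\]
\end{lemma}
\begin{proof}
Contracting $x^*$ with $x$ along their common legs gives
\[
\|\Pi_{j-s}z\|_2=d_{2j-2s}^{1/2}\,\|x_{[j-s]}^*z\|_2
=d_{2j-2s}^{1/2}\,d_{2j}^{-1}\,\|\tr_s(\Lambda f_{2j})\|_2 .
\]
By Lemma \ref{vv}, applied twice, $\Lambda f_{2j}$ differs from
$\Lambda(1_s\otimes f_{2j-2s}\otimes1_s)$ by $\lesssim q^{s-j}\|\Lambda\|_2$ in
$2$-norm. The $s$ extreme inputs on each side of the difference pass through
$f_s$, so $\tr_s$ increases its $2$-norm by a factor of at most $d_s$. And
$\tr_s$ of the second operator is $(\tr_s\Lambda)f_{2j-2s}$.
\end{proof}

On their first $k$ strings $z^1$ and $z^2$ are supported under
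$f_{k-\ell}\otimes f_\ell$. For $0\leq i\leq s$ and $a=1,2$ put
$z^{a,i}=\cap_iz^a\cup_i$, with the caps and cups at this junction. Put
$z^{3,0}=z^3$, and $z^{3,i}=0$ for $i>0$. Each $z^{a,i}$ lies in the range of
$\Pi_{\ell+i}$.

\begin{lemma}\label{orth}
$(\Tr R_a)^{1/2}\,\|\Pi_{\ell+i-s}\,z^{a,i}\|_2\lesssim q^{e+2-s}$.
\end{lemma}
\begin{proof}
The caps turn $v_\ell$ into $\sqrt{d_{n-1}}$ times a rotation of $T$ with $i$
more inputs. So $\cap_iX\cup_i$ is as in Lemma \ref{proj}, with $j=\ell+i$. Here
$\Lambda$ is $d_{n-1}$ times $T$ and $T^*$ joined along $e$ legs, so
$\|\Lambda\|_2\asymp q^{e/2+\ell}$. The extreme input and the extreme output of
$\Lambda$ are adjacent legs of $T$, so $\tr_s\Lambda=0$. As $\ell\geq2s$,
\[
\|\Pi_{\ell+i-s}(\cap_iX\cup_i)\|_2\lesssim q^{e/2-s}.
\]
Now $z^{1,i}$ and $z^{2,i}$ are obtained from $\cap_iX\cup_i$ by linear maps
acting on its last $2k$ strings and on new strings. These maps commute with
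$\Pi_{\ell+i-s}$, and their norms are $\lesssim1$ and $\lesssim q^{2-e'/2}$. This
proves the cases $a=1,2$.

For $(x\otimes1)b$ we have $j=\ell$, and $\Lambda$ is $f_\ell$ placed beside a
rotation of $b$. By \eqref{bnorm}, both $\|\Lambda\|_2$ and
\[
\|\tr_s\Lambda\|_2=d_\ell\,d_{\ell-s}^{-1/2}\,\|\Tr^L_sb\|_2
\]
are $\lesssim q^{\ell+(e+e')/2-2}$. Lemma \ref{proj} gives
$\|\Pi_{\ell-s}z^3\|_2\lesssim q^{(e-e')/2-s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
Put $G_i=Ff_{k-2i}\in\F(A\otimes(k-2i))$. It does not depend on $\ell$, and
$\|G_i\|\asymp q^{k/2-i}$. Apply \eqref{fusion} to $f_{k-\ell}\otimes f_\ell$,
and let $Q$ be the sum of the terms with $i>s$. By condition 1,
\[
\ip F{z^a}=\sum_{i\leq s}\theta_i^{-1}\ip{G_i}{z^{a,i}}+\ip{FQ}{z^a}
\qquad(a=1,2).
\]
Also $\ip F{z^3}=\ip{G_0}{z^3}$, since $z^3=f_kz^3$. As
$\Tr Q\lesssim q^{k-2s}$, Lemmas \ref{restrict} and \ref{size} give
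\[
|\ip{FQ}{z^a}|\lesssim q^{e+k/2-s}\eta .
\]

Put $G_{i,\ell}=(\Pi_{\ell+i}-\Pi_{\ell+i-s})G_i$. Then
\[
\ip{G_i}{z^{a,i}}=\ip{G_{i,\ell}}{z^{a,i}}+\ip{G_i}{\Pi_{\ell+i-s}\,z^{a,i}} .
\]
In the first term move the cups and caps, which pass through $f_i$, onto
$G_{i,\ell}$. This produces an element of $\F(A\otimes k)$ of norm
$d_i\|G_{i,\ell}\|$. So by Lemma \ref{size} the first term is
$\lesssim q^{e+i}\eta\|G_{i,\ell}\|$. By Lemmas \ref{restrict} and \ref{orth} the
second is $\lesssim q^{e+2-s}\|G_i\|$.

Combining these estimates with \eqref{move} and \eqref{three}, we have for every
$\ell$
\[
|\ip Fx|\lesssim\eta\sum_{i\leq s}\|G_{i,\ell}\|
+q^{k/2}\big(q^{2-s}+q^{-s}\eta\big).
\]
For fixed $i$ the $s^2$ vectors $G_{i,\ell}$ are mutually orthogonal components
of $G_i$. The average of their norms is therefore at most $\|G_i\|/s$. Averaging
over $\ell$ and taking the supremum over $A$, $F$ and $x$, we find
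\[
\varepsilon_k\lesssim(s^{-1}+q^{-s})\eta+q^{2-s}
\lesssim\big(s^{-1/2}+s^{1/2}q^{-s}\big)\varepsilon_k+q^{2-s}.
\]
Since $q>1.3$, the first term on the right can be absorbed into the left side
once $s$ exceeds an absolute constant.
\end{proof}

\section{Finite depth.}

Suppose that $\mathfrak P$ has infinite depth and that $n$ is large enough for
Corollary \ref{norm}. Put $\lambda=q^{9/10}+q^{-9/10}$ and
$\gamma=\log(\delta/\lambda)$, so that $\gamma\asymp\log\delta$. We take $A$ to
be a single string. Let $E$ be the Jones projection on $A$ and the next string.
Then $y=E-\delta^{-2}\in\End(A\otimes f_1)$ has defect $0$.

\begin{lemma}\label{boundary}
There is $F\in\F(A)$ with $F_0=0$, $\|F\|\leq4\delta^{1/2}\log\delta$ and
$\ip Fy\geq2\gamma$.
\end{lemma}
\begin{proof}
Tensoring simple objects on the left with a string gives two graphs, which
duality identifies with the principal graphs. On each of them, with adjacency
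operator $\Gamma$, put $\xi=\sum_m\lambda^{-m}\Gamma^m1_*$. The sum converges by
Corollary \ref{norm}, $\xi$ is strictly positive, and
$\Gamma\xi\leq\lambda\xi$. Let $L_m\in\End(m)$ act by $\log(\xi(Z)/d(Z))$ on the
$Z$-isotypic part. By Jensen's inequality
\[
\Tr L_{m+1}-\delta\Tr L_m\leq-\gamma\delta^{m+1},
\]
where the extra string is on the left.

Put $D_m=L_{m+1}-1\otimes L_m\in\End(A\otimes m)$. These operators satisfy
condition 1. Both $\xi$ and $d$ change by a factor of at most $\delta$ along an
edge, so $\|D_m\|\leq2\log\delta$. We have $\Tr D_m\leq-\gamma\delta^{m+1}$ and
\[
\Tr(D_mE)=\Tr L_{m-1}-\delta^{-1}\Tr L_m\geq\gamma\delta^{m-1}.
\]
Thus $\Tr(D_my)\geq2\gamma\delta^{m-1}$.

Let $F_m$ be the limit, along a fixed free ultrafilter, of the Ces\`aro means in
$l$ of $\delta^{-l}\Tr_lD_{m+l}$. Then $F\in\F(A)$ and $\ip Fy\geq2\gamma$. As
$A$ is simple, $F_0$ is a scalar. Subtract it from every $F_m$.
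\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $s$ and $k$ as in Theorem \ref{estimate}, suppose $n>4k$, and let $F$ be as
in Lemma \ref{boundary}. Consider
\[
Z=v\,y^{(n-1)}v^*\in\End(A\otimes f_{n+1}).
\]
For $2\leq j\leq n-2$ the algebra $\End(A\otimes f_j)$ lies in $TL$, so it has no
nonzero element of defect $0$. Therefore
\[
Z=\alpha f_{n+1}+\beta y^{(n+1)}+Z_{<3}
\]
for some scalars $\alpha,\beta$. The product $EvE$ vanishes, since it contains a
cap on $T$. It follows that $\Tr(yvyv^*)=-\delta^{-3}d_{n-1}$, and so $\beta<0$.

By Lemma \ref{lengthen} we have $\ip F{f_{n+1}}=0$ and
$\ip F{y^{(m)}}\geq2\gamma q^{m-1}$. Since $\ip FZ=\ip F{y^{(n-1)}}$,
\[
2\gamma q^{n-2}\leq\ip F{y^{(n-1)}}-\beta\ip F{y^{(n+1)}}=\ip F{Z_{<3}} .
\]
Now $\|Z\|_2=\|y^{(n-1)}\|_2\lesssim q^{(n-2)/2}$. By Lemma \ref{use} the right
side is $\lesssim\varepsilon_kq^n\log\delta$. So Theorem \ref{estimate} gives
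\[
1\lesssim q^2\varepsilon_k\lesssim q^{4-s}.
\]
Since $q>1.3$, this is false when $s$ is a large enough absolute constant. Fix
such an $s$, and choose $n_0\geq4k$ large enough for Proposition \ref{gap}.
\end{proof}

\section{Integer index.}

The supplementary argument is in the spirit of Feit and Higman \cite{fh}.

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main} and \cite{eno} we need only exclude finite depth with
$\delta^2\in\mathbb Z$ and $n\geq9$. Let $\mathcal C$ be the even part of
$\mathfrak P$. The dimensions of its simple objects form the normalised
Perron--Frobenius vector of an integer matrix with eigenvalue $\delta^2$, so they
are rational.

Let $\nu$ be the spectral measure of the two-string object $W$ in the fusion
algebra, for the trace $\tau=\dim\Hom(1,\cdot)$. By \cite[Theorem 2.13]{ostrik},
$\tau$ is a combination of the irreducible characters with coefficients
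$d(Z)/\dim\mathcal C$, for certain objects $Z$ of the Drinfeld centre. So the
atoms of $\nu$ have rational mass. Its moments are integers, so $\nu$ is
invariant under Galois conjugation.

The atoms are totally nonnegative algebraic integers. By Siegel's theorem
\cite{siegel}, the conjugates of such a number have mean at least $3/2$, unless
it is $0$ or $1$. The mean of $\nu$ is $\tau(W)=1$, so
\[
3\nu(\{0\})+\nu(\{1\})\geq1 .
\]
On the other hand $f_0,f_2,\dots,f_8$ are distinct simple objects, so they are
orthonormal polynomials in $W$. Their values at $0$ are $\pm1$, and their values
at $1$ are $1,0,-1,1,0$. Bessel's inequality gives $\nu(\{0\})\leq1/5$ and
$\nu(\{1\})\leq1/3$. But $3/5+1/3<1$.
\end{proof}

\begin{corollary}
Let $N\geq5$ and let $G$ be a proper closed quantum subgroup of $S_N^+$, with
fundamental representation $u$. Then $G$ has more invariant vectors in
$u^{\otimes n_0}$ than $S_N^+$ has.
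\end{corollary}
\begin{proof}
If $G$ is not transitive there is an extra invariant vector already in $u$.
Otherwise the invariant vectors form a subfactor planar algebra of index $N$,
which is $TL$ only for $G=S_N^+$ \cite{banica}. Apply Corollary \ref{cor}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{amp} N.~Afzaly, K.~Morrison and D.~Penneys, The classification of
subfactors with index at most $5\frac14$, arXiv:1509.00038.
\bibitem{banica} T.~Banica, Quantum automorphism groups of homogeneous graphs,
\emph{J. Funct. Anal.} 224 (2005).
\bibitem{bmps} S.~Bigelow, K.~Morrison, E.~Peters and N.~Snyder, Constructing the
extended Haagerup planar algebra, \emph{Acta Math.} 209 (2012).
\bibitem{cg} F.~Calegari and Z.~Guo, Abelian spiders, arXiv:1502.00035.
\bibitem{cms} F.~Calegari, K.~Morrison and N.~Snyder, Cyclotomic integers, fusion
categories, and subfactors, arXiv:1004.0665.
\bibitem{eno} P.~Etingof, D.~Nikshych and V.~Ostrik, On fusion categories,
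\emph{Ann. of Math.} 162 (2005).
\bibitem{fh} W.~Feit and G.~Higman, The nonexistence of certain generalized
polygons, \emph{J. Algebra} 1 (1964).
\bibitem{gjs} A.~Guionnet, V.~F.~R.~Jones and D.~Shlyakhtenko, Random matrices,
free probability, planar algebras and subfactors, in \emph{Quanta of Maths},
Clay Math. Proc. 11 (2010).
\bibitem{ivanov} A.~A.~Ivanov, Bounding the diameter of a distance-regular graph,
\emph{Soviet Math. Dokl.} 28 (1983).
\bibitem{izumi} M.~Izumi, Non-commutative Poisson boundaries and compact quantum
group actions, \emph{Adv. Math.} 169 (2002).
\bibitem{quad} V.~F.~R.~Jones, Quadratic tangles in planar algebras,
arXiv:1007.1158.
\bibitem{jms} V.~F.~R.~Jones, K.~Morrison and N.~Snyder, The classification of
subfactors of index at most 5, arXiv:1304.6141.
\bibitem{jsw} V.~F.~R.~Jones, D.~Shlyakhtenko and K.~Walker, An orthogonal
approach to the subfactor of a planar algebra, arXiv:0807.4146.
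\bibitem{kl} L.~Kauffman and S.~Lins, \emph{Temperley--Lieb recoupling theory and
invariants of 3-manifolds}, Ann. of Math. Studies 134 (1994).
\bibitem{ny} S.~Neshveyev and M.~Yamashita, Poisson boundaries of monoidal
categories, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017).
\bibitem{ostrik} V.~Ostrik, Pivotal fusion categories of rank 3,
\emph{Mosc. Math. J.} 15 (2015).
\bibitem{popa} S.~Popa, An axiomatization of the lattice of higher relative
commutants of a subfactor, \emph{Invent. Math.} 120 (1995).
\bibitem{siegel} C.~L.~Siegel, The trace of totally positive and real algebraic
integers, \emph{Ann. of Math.} 46 (1945).
\bibitem{vv} S.~Vaes and R.~Vergnioux, The boundary of universal discrete quantum
groups, exactness, and factoriality, \emph{Duke Math. J.} 140 (2007).
\bibitem{zuk} A.~\.Zuk, Property (T) and Kazhdan constants for discrete groups,
\emph{Geom. Funct. Anal.} 13 (2003).
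\end{thebibliography}

\end{document}
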